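\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{mainthm}[theorem]{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Hk}{\mathcal{H}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\hsum}{\sideset{}{^h}\sum}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{The complete main term in the fifth moment of automorphic $L$-functions of prime power level}
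\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We evaluate the shifted fifth moment of automorphic $L$-functions of even weight $k\geq 4$ and level $p^\nu$ with an error that tends to zero as $\nu\to\infty$. This confirms unconditionally every term predicted for this moment by Conrey, Farmer, Keating, Rubinstein and Snaith, including the constant term.
\end{abstract}

\section{Introduction}

Let $H_k^*(q)$ be the set of primitive forms of weight $k$ and level $q$, and let $\sum^h$ be the harmonic average over this set. Much of what is known about the size and the vanishing of $L(1/2,f)$ comes from the moments $\sum^h L(1/2,f)^n$. Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} conjectured that, up to a small error, the $n$-th moment is an explicit polynomial in $\log q$ of degree $n(n-1)/2$.

For prime $q$, Duke \cite{D} found the first moment. Kowalski, Michel and VanderKam \cite{KMV}, building on \cite{DFI}, found the fourth. For powers of a fixed prime, the cases $n\leq 3$ are due to Rouymi \cite{R} and the case $n=4$ to Balkanova.

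\begin{theorem}[\cite{B}]
Fix a prime $p$ and an even $k\geq2$. There are $\delta>0$ and a polynomial $R_4$ of degree $6$ such that, for $q=p^\nu$ and $\nu\geq 3$,
\[
\hsum_{f\in H_k^*(q)}L(1/2,f)^4=R_4(\log q)+O(q^{-\delta}).
\]
\end{theorem}

The fourth moment corresponds to the convexity bound, so the fifth is the first one beyond it. To our knowledge, no asymptotic formula for the fifth moment has been published. The first strong upper bound is due to K{\i}ral and Young.

\begin{theorem}[\cite{KY}, theorem 1.1]
For prime $q$ and $k\in\{4,6,8,10,14\}$,
\[
\sum_{f\in H_k^*(q)}L(1/2,f)^5\ll q^{1+7/64+\varepsilon}.
\]
\end{theorem}

Similar bounds were obtained by Blomer and Khan \cite{BK} for Maass forms, by Khan \cite{Kh} in the weight aspect, and by Yang \cite{Y} for squarefree and prime power levels over totally real fields. They reach the expected exponent only under the Ramanujan conjecture. In \cite{KY} and \cite{BK} one meets a dual moment of the approximate shape
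\begin{equation}\label{dual}
q^{-1/2}\sum_{\ell\leq q^{1/2}}\ \hsum_{g\text{ of level }\ell}L(1/2,g)^4\lambda_g(q),
\end{equation}
in which $g$ may be a Maass form. This presents two obstacles. The eigenvalues $\lambda_g(q)$ are not known to be small. Moreover, the length of the sum over $\ell$ uses up the whole factor $q^{-1/2}$, so that absolute values leave a power of $\log q$ even under the Ramanujan conjecture. Other moments that lie on such a borderline were evaluated in \cite{L}, \cite{SS} and \cite{CLMR}. In those works the error term is larger than the predicted constant term.

We overcome both obstacles when $q=p^\nu$. Put $\hat q=\sqrt q/(2\pi)$, $\zeta_q(s)=(1-p^{-s})\zeta(s)$ and
\[
\Lambda_f(z)=\hat q^{\,z}\,\frac{\Gamma(k/2+z)}{\Gamma(k/2)}\,L(1/2+z,f),\qquad
M_\nu(\bz)=\hsum_{f\in H_k^*(q)}\ \prod_{i=1}^5\Lambda_f(z_i).
\]
The letter $r$ always denotes a prime different from $p$. Let
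\[
Z(\bz)=\prod_{r}\frac2\pi\int_0^\pi\prod_{i=1}^5\Bigl(1-\frac{2\cos\vartheta}{r^{1/2+z_i}}+\frac1{r^{1+2z_i}}\Bigr)^{-1}\sin^2\vartheta\,d\vartheta .
\]
Expanding the local factors gives $Z(\bz)=A(\bz)\prod_{i<j}\zeta_q(1+z_i+z_j)$, where the Euler product $A$ converges absolutely for $\Re z_i>-1/4$. Define
\[
D_\nu(\bz)=\frac{\phi(q)}{q}Z(\bz)\prod_{i=1}^5\hat q^{\,z_i}\frac{\Gamma(k/2+z_i)}{\Gamma(k/2)}.
\]
Sums over $\epsilon$ run over the sixteen $\epsilon\in\{\pm1\}^5$ with $\epsilon_1\cdots\epsilon_5=1$, and $\epsilon\bz=(\epsilon_1z_1,\dots,\epsilon_5z_5)$.

\begin{conj}[after \cite{CFKRS}, section 4.5]
The main term of $M_\nu(\bz)$ is $\sum_\epsilon D_\nu(\epsilon\bz)$.
\end{conj}

This sum is holomorphic for $|\Re z_i|<1/4$. Indeed, its poles along the hyperplanes $z_i=\pm z_j$ are at most simple, and it is invariant under the reflections in these hyperplanes.

\begin{mainthm}\label{main}
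Fix a prime $p$ and an even integer $k\geq4$. As $\nu\to\infty$,
\[
M_\nu(\bz)=\sum_\epsilon D_\nu(\epsilon\bz)+o(1),
\]
uniformly on compact subsets of the region $|\Re z_1|+\dots+|\Re z_5|<1/13$.
\end{mainthm}

\begin{remark}
For fixed imaginary shifts with distinct absolute values, all sixteen terms are bounded. An error term $O(1)$ would therefore not detect any of them.
\end{remark}

At the central point we obtain all eleven coefficients of the conjectured polynomial.

\begin{cor}\label{central}
Fix a prime $p$ and an even integer $k\geq4$. As $q=p^\nu\to\infty$,
\[
\hsum_{f\in H_k^*(q)}L(1/2,f)^5=R_5(\log q)+o(1).
\]
Here $R_5(\log q)$ is the value of $\sum_\epsilon D_\nu(\epsilon\bz)$ at $\bz=0$. The polynomial $R_5$ has degree $10$ and leading coefficient
\[
\frac{(1-1/p)^{11}}{302400}\prod_{r\neq p}\Bigl(1-\frac1r\Bigr)^3\Bigl(1+\frac3r+\frac1{r^2}\Bigr).
\]
\end{cor}

\begin{remark}
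A power saving in the error term is expected, but our proof gives no rate. Weight $2$ is excluded because its Bergman kernel is not integrable.
\end{remark}

The proof has three parts.
\begin{itemize}
\item We take a Fourier transform in the shifts and express the result through integrals of four wave packets of Eisenstein series. Regrouping the four factors produces a version of \eqref{dual}. This form of spectral reciprocity comes from Michel and Venkatesh \cite{MV}; see also \cite{Z}.
\item We bound the contribution of forms that are not tempered at $p$ in terms of itself. Self-improving inequalities of this kind appear in \cite{DI}, \cite{HB} and \cite{L}. A comparison of the levels $p^\nu,p^{\nu-1},\dots$ then shows that this contribution tends to zero if the tempered one does.
\item We prove that the Laplacian on a product of two wave packets can be approximated by polynomials in the diagonal Hecke operators. This forces the tempered contribution to tend to zero. The underlying fact is the degeneracy of critical multiplicative chaos \cite{Ka}, which Harper \cite{H} used to obtain better than square-root cancellation; see \cite{HLW} and \cite{XZ} for sums of Hecke eigenvalues. We use it through a change of measure, as in \cite{Ly}.
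\end{itemize}

Section \ref{background} collects the tools. In section \ref{preliminary} we reduce theorem \ref{main} to two statements about Fourier transforms, and section \ref{diagonal} extracts the main terms. Section \ref{representation} splits the remainder into an exceptional and a tempered part, which are treated in sections \ref{exceptional} and \ref{tempered}. The proofs are completed in section \ref{conclusion}. Implied constants may depend on $p$, $k$ and $\varepsilon$.

\section{Background information}\label{background}

\subsection{Automorphic $L$-functions and the trace formula}

Let $q=p^\nu$ with $\nu\geq3$. For $f\in H_k^*(q)$ we have $L(s,f)=\sum\lambda_f(n)n^{-s}$, where $\lambda_f(n)$ is real and vanishes for $p\mid n$. The function $\Lambda_f$ is entire, bounded in vertical strips, and either even or odd. The harmonic weight of $f$ is
\[
\varpi_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle f,f\rangle_q},\qquad \langle f,f\rangle_q=\int_{\Gamma_0(q)\backslash\mathbb H}|f(z)|^2y^{k-2}\,dx\,dy.
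\]

\begin{lemma}[\cite{R}, remark 4]
For $p\nmid n$,
\[
\hsum_{f}\lambda_f(n)=\frac{\phi(q)}q\delta_{n,1}+2\pi i^{-k}\Bigl(\sum_{q\mid c}-\frac1p\sum_{(q/p)\mid c}\Bigr)\frac{S(1,n,c)}{c}J_{k-1}\Bigl(\frac{4\pi\sqrt n}{c}\Bigr).
\]
\end{lemma}

Weil's bound and the estimate $J_{k-1}(x)\ll x^3$ give
\begin{equation}\label{petersson}
\hsum_{f}\lambda_f(n)=\frac{\phi(q)}q\delta_{n,1}+O(n^{3/2}q^{-7/2+\varepsilon}).
\end{equation}

\subsection{Hecke operators}

Let $G=\mathrm{PGL}_2$, and give $X=G(\Q)\backslash G(\A)$ its invariant probability measure. We write $gF(x)=F(xg)$, and $\A^p$ for the adeles with the place $p$ omitted. A function is \emph{spherical} at a prime if it is invariant under the integral points of $G$ at that prime. Let $L_0^2$ be the orthogonal complement in $L^2(X)$ of the characters $\chi\circ\det$, and let $F^0$ be the projection of $F$ to $L^2_0$.

For $p\nmid\ell$, let $\Hk_\ell\subset\prod_{r\mid\ell}\mathrm{GL}_2(\Q_r)$ be the set of integral matrices whose determinant is $\ell$ times a unit. If $\mathrm{GL}_2(\Z_r)$ has volume $1$, then $\Hk_\ell$ has volume $\sigma_1(\ell)=\sum_{d\mid\ell}d$. The Hecke operator
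\[
T_\ell F=\ell^{-1/2}\int_{\Hk_\ell}\gamma F\,d\gamma
\]
is self-adjoint, and multiplies the adelic lift of $f\in H_k^*(q)$ by $\lambda_f(\ell)$.

By Kim and Sarnak \cite{KS}, the exponent $7/64$ towards the Ramanujan conjecture is admissible at every prime. We work with the larger value
\[
\theta=1/8.
\]
Thus $T_\ell$ has norm $O(\ell^\theta)$ on $L_0^2$.

Suppose that $\varphi_1,\varphi_2$ are bounded, spherical at every $r$, and invariant under the diagonal matrices of $\mathrm{GL}_2(\Z_p)$. Let $F=g_1\varphi_1\cdot g_2\varphi_2$ with $g_1,g_2\in G(\A^p)$. By the Cartan decomposition, $F$ is invariant under a conjugate of the diagonal subgroup of $\mathrm{GL}_2(\widehat\Z)$. Hence it is orthogonal to every nontrivial $\chi\circ\det$, and
\begin{equation}\label{balanced}
F^0=F-\int_XF.
\end{equation}
For such $F$, any $F'\in L^2(X)$ and any $g\in G(\R)$, it follows that
\begin{equation}\label{mixing}
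\int_{\Hk_\ell}\langle g\gamma F,F'\rangle\,d\gamma=\sigma_1(\ell)\int_XF\int_X\overline{F'}+O(\ell^{5/8}\|F\|\,\|F'\|).
\end{equation}

In an unramified unitary representation of $G(\Q_r)$ with Satake parameters $\alpha^{\pm1}$, the spherical matrix coefficient at $\mathrm{diag}(1,r^n)$, $n\geq0$, is
\begin{equation}\label{macdonald}
\omega(n)=\frac{r^{-n/2}}{1+1/r}\Bigl(U_n-\frac{U_{n-2}}r\Bigr),\qquad U_n=\frac{\alpha^{n+1}-\alpha^{-n-1}}{\alpha-\alpha^{-1}}.
\end{equation}
The same formula holds at $p$.

\subsection{Projection onto primitive forms}

For $g=\mat abcd\in G(\R)$ put $\|g\|^2=(a^2+b^2+c^2+d^2)/|\det g|$. We normalize the Haar measure so that $\int h(\|g\|^2)\,dg=\int_2^\infty h(x)\,dx$.

Let $\beta$ be the complex conjugate of the lowest weight matrix coefficient of the discrete series of weight $k$, multiplied by the formal degree. Then
\begin{equation}\label{bergman}
\beta(g)\ll\|g\|^{-k}\leq\|g\|^{-4},
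\end{equation}
so $\beta$ is integrable. The operator $F\mapsto\int\beta(g)\,gF\,dg$ is the orthogonal projection of $L^2(X)$ onto the closed span of the holomorphic cusp forms of weight $k$; see \cite{KL}.

For $i<j$, let $K_{[i,j]}$ be the group of matrices $\mat abcd$ with $a,d\in\Z_p^\times$, $b\in p^{-i}\Z_p$ and $c\in p^j\Z_p$. Let $e_{[i,j]}$ denote the average over this group.

\begin{lemma}[Nelson, \cite{N}]
For $\nu\geq3$ the operator
\[
e_\nu^*=e_{[0,\nu]}-e_{[1,\nu]}-e_{[0,\nu-1]}+e_{[1,\nu-1]}
\]
is the orthogonal projection onto the new vectors of conductor $p^\nu$.
\end{lemma}

The involution $w_\nu=\mat01{p^\nu}0\in G(\Q_p)$ conjugates $K_{[i,j]}$ to $K_{[\nu-j,\nu-i]}$, so it commutes with $e_\nu^*$. For $\varphi$ spherical at $p$, put
\[
\varphi^\flat=\varphi-e_{[1,2]}\varphi=\varphi-\frac1p\sum_{b\bmod p}\mat1{b/p}01\varphi .
\]
This function is $K_{[0,2]}$-invariant. If $\psi$ is also spherical at $p$, then
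\begin{equation}\label{new}
e_\nu^*(\varphi\cdot w_\nu\psi)=\varphi^\flat\cdot w_\nu\psi^\flat .
\end{equation}
Indeed, on $K_{[0,\nu]}$-invariant functions $e_\nu^*=(1-e_{[1,\nu]})(1-e_{[0,\nu-1]})$. There $e_{[1,\nu]}$ is the average over the matrices $\mat1{b/p}01$, which fix $w_\nu\psi$ and $w_\nu\psi^\flat$. The statement for $e_{[0,\nu-1]}$ is symmetric.

\subsection{Wave packets of Eisenstein series}

For $\kappa\in\{0,k\}$ and $s=1/2+u$, let $\Eis_\kappa(u)$ be the adelic lift of
\[
c(u)\sum_{\gamma\in\Gamma_\infty\backslash \mathrm{SL}_2(\Z)}(\Im\gamma z)^s\Bigl(\frac{|j(\gamma,z)|}{j(\gamma,z)}\Bigr)^{\kappa},\qquad c(u)=\pi^{-s}\Gamma(s+\kappa/2)\zeta(2s),
\]
where $j(\gamma,z)$ is the usual factor of automorphy. This series is even in $u$, and its constant term is $c(u)y^{1/2+u}+c(-u)y^{1/2-u}$. For $u=it$ and $n>0$, its $n$-th Fourier coefficient is
\begin{equation}\label{fourier}
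i^\kappa\,\frac{\tau_t(n)}{\sqrt n}\,W_{\kappa/2,it}(4\pi ny),\qquad\tau_t(n)=\sum_{ab=n}(a/b)^{it}.
\end{equation}

A \emph{packet} with parameter $\eta\in\R$ is a function
\[
\varphi=\int_\R P(t)\,t^2(t^2+\tfrac14)\,e^{-2t^2-it\eta}\,\Eis_\kappa(it)\,dt,
\]
or the complex conjugate of one. The polynomial $P$ will belong to a fixed finite set.

Let $\pi_t$ be the representation of $G(\A)$ induced from $|\cdot|^{it}\otimes|\cdot|^{-it}$. By the Plancherel theorem for Eisenstein series, $\varphi$ lies in the part $\int^\oplus_{t>0}\pi_t\,dt$ of $L^2(X)$. Its component in $\pi_t$ has weight $\pm\kappa$, is spherical at all primes, and has norm $O(te^{-t^2})$. Moreover,
\begin{equation}\label{norms}
\|\varphi\|_2\ll1,\qquad\|\varphi\|_\infty\ll e^{|\eta|/2},\qquad\|\varphi\|_4^2\ll e^{|\eta|/2}.
\end{equation}
For the second bound we work in the standard fundamental domain, where the nonzero Fourier modes contribute $O(1)$. In the two parts of the constant term we move the contour to $\Re u=-1/2$ and $\Re u=1/2$ respectively. The poles are cancelled by $t^2(t^2+1/4)$. The third bound follows from the first two.

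A \emph{pair} is a function $\Phi=\varphi_1^\flat\otimes\overline{\varphi_2^\flat}$ on $X\times X$, where $\varphi_1,\varphi_2$ are packets. If their parameters are $\eta_1,\eta_2$, we put
\[
Y_\Phi(L)=1+e^{(|\eta_1|+|\eta_2|)/2}L^{-3/8}\qquad(L>0).
\]
Let $\Omega$ be the operator that multiplies the component in $\pi_{t_1}\otimes\pi_{t_2}$ by $t_1^2+t_2^2$. Then $\Omega\Phi$ is a sum of two pairs with the same parameters as $\Phi$. For any function $\Phi$ on $X\times X$ and any $g\in G(\A^p)$ we write
\[
\Phi_g(x)=\Phi(xg,x).
\]

\section{The fifth moment: preliminary steps}\label{preliminary}

Put $E_\nu(\bz)=M_\nu(\bz)-\sum_\epsilon D_\nu(\epsilon\bz)$. Let $\Delta(\bz)$ be the product of the images of
\[
(z_1+z_2)(z_1+z_2+1)(z_1+z_2+z_3+z_4)(z_1z_2+z_3z_4)
\]
under all signed permutations of $z_1,\dots,z_5$. For $F=M_\nu,D_\nu,E_\nu$ and $\by\in\R^5$, define
\[
\widehat F(\by)=\int_{\R^5}\Delta(i\bt)F(i\bt)\,e^{-\bt\cdot\bt-i\bt\cdot\by}\,d\bt .
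\]
Then $\widehat E_\nu(\by)=\widehat M_\nu(\by)-\sum_\epsilon\widehat D_\nu(\epsilon\by)$. Both $\widehat M_\nu$ and $\widehat E_\nu$ are invariant under permutations and under an even number of sign changes. It therefore suffices to study them for \emph{dominant} $\by$, which means
\[
y_1\geq y_2\geq y_3\geq y_4\geq|y_5|.
\]
Write $|\by|=\max|y_i|$ and $\Sigma\by=y_1+\dots+y_5$. For dominant $\by$ we have $|\by|=y_1\leq\Sigma\by$ and $\Sigma(\epsilon\by)\leq\Sigma\by$.

\begin{theorem}\label{fouriermain}
\textup{(i)} Uniformly for $\nu\geq4$ and $\by\in\R^5$, one has $\widehat E_\nu(\by)\ll e^{-|\by|/13}$.

\textup{(ii)} For each fixed $\by$, one has $\widehat E_\nu(\by)\to0$ as $\nu\to\infty$.
\end{theorem}

\begin{proof}[Deduction of theorem \ref{main}]
By Fourier inversion and analytic continuation,
\[
\Delta(\bz)E_\nu(\bz)e^{\bz\cdot\bz}=(2\pi)^{-5}\int_{\R^5}\widehat E_\nu(\by)e^{\bz\cdot\by}\,d\by
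\]
for $\sum|\Re z_i|<1/13$. Dominated convergence shows that $\Delta E_\nu\to0$ locally uniformly in this region. Through any point of the region there is a complex line on which $\Delta$ is not identically zero. In this line, choose a small circle around the point that avoids the zeros of $\Delta$. The maximum principle on this circle and on its small translates gives $E_\nu\to0$ uniformly near the point.
\end{proof}

\section{Asymptotic evaluation of the diagonal term}\label{diagonal}

The function $\Delta D_\nu$ is holomorphic for $\Re z_i>-1/4$. Moving each contour to $\Re z_i=\pm1/5$, we find
\begin{equation}\label{dbound}
\widehat D_\nu(\by)\ll\exp\Bigl(-\frac15\sum_{i=1}^5|y_i-\log\hat q|\Bigr).
\end{equation}

\begin{prop}\label{short}
If $\by$ is dominant and $\Sigma\by\geq\frac45\log q$, then $\widehat E_\nu(\by)\ll e^{-y_1/9}$.
\end{prop}

\begin{proof}
Let $p\nmid n_1\cdots n_5$. By the Hecke relations, $\prod\lambda_f(n_i)$ is a sum of at most $\prod\tau_0(n_i)$ terms $\lambda_f(n)$ with $n\leq n_1\cdots n_5$. The number of terms with $n=1$ is the coefficient of $\prod n_i^{-1/2-z_i}$ in $Z(\bz)$. Hence \eqref{petersson} gives
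\[
M_\nu(\bz)-D_\nu(\bz)\ll q^{-7/2+\varepsilon}\,\hat q^{\,5(2+\varepsilon)}\qquad(\Re z_i=2+\varepsilon).
\]
We move the contours to these lines and use $q\leq e^{5\Sigma\by/4}$. For small $\varepsilon$ this yields
\[
\widehat M_\nu(\by)-\widehat D_\nu(\by)\ll q^{3/2+4\varepsilon}e^{-2\Sigma\by}\ll e^{-\Sigma\by/9}.
\]
If $\epsilon\neq(1,\dots,1)$, then $\epsilon_i=-1$ for some $i\leq4$. It follows that $\sum_j|\epsilon_jy_j-\log\hat q|\geq y_1-O(1)$. By \eqref{dbound}, the other fifteen terms are $O(e^{-y_1/5})$.
\end{proof}

\section{Non-diagonal term: integral representation}\label{representation}

\subsection{Applying the Rankin--Selberg method}

\begin{lemma}\label{rankin}
Let $\mathbf f$ be the adelic lift of $y^{k/2}f(z)$, where $f\in H_k^*(q)$. For imaginary $u$ and $v$,
\[
\langle\Eis_k(u)\cdot w_\nu\Eis_0(v),\mathbf f\rangle=c_0\,\varpi_f^{1/2}\,\|\mathbf f\|\,\Lambda_f(v+u)\Lambda_f(v-u).
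\]
The real constant $c_0\neq0$ depends only on $k$ and $p$.
\end{lemma}

\begin{proof}
On functions spherical at $p$, the operator $w_\nu$ is the substitution $z\mapsto qz$. Let $E$ and $E_\infty$ be the weight zero Eisenstein series attached to the cusp $\infty$ for $\mathrm{SL}_2(\Z)$ and $\Gamma_0(q)$. With $s=1/2+v$,
\[
E(qz,s)=q^s(1-p^{-2s})E_\infty(z,s)+p^{-s}E(qz/p,s).
\]
The last term has level $q/p$, so it contributes nothing. For large $\Re v$ we unfold $E_\infty$ and insert \eqref{fourier} with $u=it$. We then use
\begin{gather*}
\zeta_q(1+2v)\sum_n\frac{\lambda_f(n)\tau_t(n)}{n^{1/2+v}}=L(\tfrac12+v+u,f)L(\tfrac12+v-u,f),\\
\int_0^\infty e^{-y/2}W_{k/2,u}(y)\,y^{v+(k-1)/2}\,\frac{dy}y=\frac{\Gamma(k/2+v+u)\Gamma(k/2+v-u)}{\Gamma(1/2+v)};
\end{gather*}
the second formula is \cite[7.621.11]{GR}. The integral over $\Gamma_0(q)\backslash\mathbb H$ is therefore
\[
i^k\pi^{-1/2}(4\pi)^{(1-k)/2}\,\Gamma(k/2)^2\,q^{1/2}\Lambda_f(v+u)\Lambda_f(v-u).
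\]
We continue this analytically in $v$. To pass to the probability measure, we divide by the volume $\frac\pi3(1+1/p)q$. Since $\varpi_f\|\mathbf f\|^2$ is a constant multiple of $1/q$, the lemma follows.
\end{proof}

Given $L>0$ and a function $V(x)\ll(1+x)^{-10}$, define a complex measure $\rho_L$ on $G(\A^p)$ by
\[
\int h\,d\rho_L=\frac1{L^2}\sum_{p\nmid\ell}V\Bigl(\frac\ell L\Bigr)\int_{G(\R)}\beta(g)\int_{\Hk_\ell}h(g\gamma)\,d\gamma\,dg .
\]
For $F,F'\in L^2(X)$ put
\[
B_\nu(F,F')=p^{\nu/2}\langle F^0,w_\nu F'^{\,0}\rangle .
\]

\begin{prop}\label{rep}
Let $L=\hat qe^{-y_1}$. Then
\[
\widehat M_\nu(\by)=\frac L{\sqrt q}\sum_{(\Phi,\Psi,V)}\int\Bigl[B_\nu\bigl((\Omega\Phi)_g,\Psi_g\bigr)-B_\nu\bigl(\Phi_g,(\Omega\Psi)_g\bigr)\Bigr]\,d\rho_L(g).
\]
The sum is over $O(1)$ triples, which do not depend on $\nu$ or $y_1$. Up to signs, the pairs $\Phi$ have parameters $y_2-y_3,\ y_4-y_5$, and the pairs $\Psi$ have parameters $y_2+y_3,\ y_4+y_5$.
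\end{prop}

\begin{proof}
Substitute $(t_2,t_3,t_4,t_5)=(b_1+a_1,b_1-a_1,b_2+a_2,b_2-a_2)$. By construction, $\Delta(i\bt)$ is divisible by
\begin{equation}\label{factors}
(a_1^2-a_2^2)(a_1^2+a_2^2-b_1^2-b_2^2)\prod_{x=a_1,a_2,b_1,b_2}x^2(x^2+\tfrac14).
\end{equation}
We keep the product over $x$ and expand the rest of $\Delta(i\bt)$ into monomials.

For each monomial, the integral over $t_1$ has the form
\[
\int_\R t^ne^{-t^2-ity_1}\Lambda_f(it)\,dt=\frac1L\sum_{p\nmid\ell}V\Bigl(\frac\ell L\Bigr)\sqrt\ell\,\lambda_f(\ell),
\]
where $xV(x)=\Gamma(k/2)^{-1}\int t^ne^{-t^2}\Gamma(k/2+it)x^{-it}\,dt$. Moving the contour to $\Re(it)=-1$ or to $\Re(it)=9$ shows that $V(x)\ll(1+x)^{-10}$.

The products $\Lambda_f(ib+ia)\Lambda_f(ib-ia)$ are real. By lemma \ref{rankin} and \eqref{new}, the other four integrals, multiplied by $\varpi_f$, give a constant multiple of
\[
\frac{\langle F_1,\mathbf f\rangle\langle\mathbf f,F_2\rangle}{\|\mathbf f\|^2},\qquad F_i=\varphi_i^\flat\cdot\overline{w_\nu\psi_i^\flat}.
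\]
Here $\varphi_i$ is a packet of weight $k$ in the variable $a_i$, and $\psi_i$ is a packet of weight $0$ in the variable $b_i$. We absorb the constant into $V$.

The function $F_1$ is fixed by $e_\nu^*$ and is spherical at every $r$. Its holomorphic projection therefore lies in the span of the $\mathbf f$ with $f\in H_k^*(q)$. Summing over $f$, we obtain $L\int\langle gF_1,F_2\rangle\,d\rho_L(g)$. Since $g$ commutes with $w_\nu$, the four factors can be regrouped:
\begin{equation}\label{regroup}
\langle gF_1,F_2\rangle=\langle\Phi_g,w_\nu\Psi_g\rangle,\qquad\Phi=\varphi_1^\flat\otimes\overline{\varphi_2^\flat},\quad\Psi=\psi_1^\flat\otimes\overline{\psi_2^\flat}.
\end{equation}
By \eqref{balanced}, this equals $q^{-1/2}B_\nu(\Phi_g,\Psi_g)+\int_X\Phi_g\int_X\overline{\Psi_g}$.

The number $\int_X\Phi_g=\langle g\varphi_1^\flat,\varphi_2^\flat\rangle$ pairs only components with $a_1^2=a_2^2$. These terms therefore cancel, because of the first factor in \eqref{factors}. The second factor in \eqref{factors} arranges the remaining terms as stated.
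\end{proof}

\subsection{Separating the tempered and exceptional parts}

Let $\mathcal A=\{\alpha\in\R:1\leq|\alpha|\leq p^\theta\}$.

\begin{lemma}\label{local}
Let $F,F'\in L^2(X)$ be $K_{[0,2]}$-invariant. For $\nu\geq6$,
\[
B_\nu(F,F')-B_{\nu-2}(F,F')=C_\nu(F,F')+\int_{\mathcal A}\alpha^\nu\,d\sigma_{F,F'}(\alpha).
\]
The form $C_\nu$ is sesquilinear, and
\[
C_\nu(F,F')\ll\|F\|\,\|F'\|,\qquad C_\nu(T_rF,F')=C_\nu(F,T_rF').
\]
The measure $\sigma_{F,F'}$ is sesquilinear and independent of $\nu$. The measure $\sigma_{F,F}$ is nonnegative and has mass $O(\|F\|^2)$.
\end{lemma}

\begin{proof}
For $j\geq3$ the matrices $\mat1{b/p}01$ fix $w_jF'$. We may therefore replace $F$ by $e_{[1,2]}F$, and then do the same with $F'$.

Decompose $L_0^2$ into irreducible representations $\pi$ of $G(\Q_p)$. These are infinite-dimensional. Those with a vector fixed by the Iwahori subgroup $K_{[1,2]}$ are of two kinds.

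If $\pi$ is an unramified twist of the Steinberg representation, then $|\langle F,w_jF'\rangle|\leq p^{3-j}\|F\|\|F'\|$ for such vectors. We put these terms into $C_\nu$.

Otherwise $\pi$ is unramified, with $|\alpha|=1$ or $\alpha\in\mathcal A$. Let $v_0$ be a spherical unit vector and $v_m=\mathrm{diag}(1,p^m)v_0$. The fixed vectors are spanned by $v_1$ and $v_2$. By \eqref{macdonald}, $|\langle v_1,v_2\rangle|$ is bounded away from $1$. Hence $F=c_1v_1+c_2v_2$ and $F'=c_1'v_1+c_2'v_2$ with $c_m\ll\|F\|$ and $c_n'\ll\|F'\|$. We have $w_jv_n=v_{j-n}$, so $\langle v_m,w_jv_n\rangle=\omega(j-m-n)$. Since $U_n-U_{n-2}=\alpha^n+\alpha^{-n}$, the contribution of $\pi$ to $B_\nu-B_{\nu-2}$ is
\[
\sum_{x=\alpha,\,\alpha^{-1}}x^\nu\,\frac{p-x^{-2}}{p+1}\Bigl(\sum_{m=1}^2c_mp^{m/2}x^{-m}\Bigr)\Bigl(\sum_{n=1}^2\overline{c_n'}\,p^{n/2}x^{-n}\Bigr).
\]
The terms with $|x|\leq1$ go into $C_\nu$. If $|x|>1$, then $x$ is real and the coefficient of $x^\nu$ is a bounded nonnegative Hermitian form. These coefficients define $\sigma$.

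In the presence of multiplicities, $c_m$ and $c_n'$ lie in a multiplicity space and their products are read as inner products. The operators $T_r$ act on the multiplicity spaces and are self-adjoint, which gives the stated symmetry of $C_\nu$.
\end{proof}

\section{Exceptional part: estimation on average}\label{exceptional}

We compare $\rho_L$ with the positive measure $\mu_L$ defined by
\[
\int h\,d\mu_L=\frac1{L^2}\sum_{p\nmid\ell}\int_{G(\R)}e^{-\pi\ell\|g\|^2/L}\int_{\Hk_\ell}h(g\gamma)\,d\gamma\,dg .
\]
The following theorem replaces the loss $q^\theta$ in \eqref{dual} by $(1+q/L^2)^\theta$.

\begin{theorem}\label{key}
Let $\Phi$ be a pair. Uniformly for $L>0$, $\nu\geq0$ and $h\in G(\R)$,
\[
\int\!\!\int_{\mathcal A}|\alpha|^\nu\,d\sigma_{\Phi_{gh},\Phi_{gh}}(\alpha)\,d\mu_L(g)\ll\Bigl(1+\frac{p^\nu}{L^2}\Bigr)^\theta Y_\Phi(L).
\]
\end{theorem}

\subsection{Two mean values}

\begin{lemma}\label{means}
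Uniformly for $L>0$ and $h\in G(\R)$,
\[
\int\|\Phi_{gh}\|^2\,d\mu_L(g)\ll Y_\Phi(L),\qquad\int\Bigl|\int_X\Phi_{gh}\Bigr|^2d\mu_L(g)\ll\frac1L .
\]
\end{lemma}

\begin{proof}
We have $\|\Phi_{gh}\|^2=\langle gh|\varphi_1^\flat|^2,|\varphi_2^\flat|^2\rangle$ and
\[
\int_{G(\R)}e^{-\pi\ell\|g\|^2/L}\,dg=\frac{L}{\pi\ell}e^{-2\pi\ell/L}.
\]
The first bound now follows from \eqref{mixing} and \eqref{norms}.

The set $\Hk_\ell$ is the union, over $d^2n=\ell$, of the double cosets of $\mathrm{diag}(d,dn)$. Such a double coset has volume $\iota(n)=n\prod_{r\mid n}(1+1/r)$. For $\gamma$ in it and $g\in G(\R)$, the Plancherel theorem and \eqref{macdonald} give
\[
\int_X\Phi_{g\gamma h}=\frac{\sqrt n}{\iota(n)}\sum_{c^2m=n}\frac{\mu(c)}c\int_0^\infty a(t)\tau_t(m)\,dt .
\]
Here $a(t)$ does not depend on $\gamma$. It satisfies $a(t)\ll te^{-t^2}\|gh\|^{-3/4}$, by the standard bound for tempered matrix coefficients of $G(\R)$. Cauchy's inequality in $c$ yields
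\[
\int_{\Hk_\ell}\Bigl|\int_X\Phi_{g\gamma h}\Bigr|^2d\gamma\ll\sum_{c^2d^2m=\ell}\Bigl|\int_0^\infty a(t)\tau_t(m)\,dt\Bigr|^2 .
\]
We sum over $m$ by lemma \ref{sieve} with $N=L/(\pi c^2d^2\|g\|^2)$, and then over $c$ and $d$. The second mean value is thus
\[
\ll\frac1L\int_{G(\R)}\|g\|^{-2}\|gh\|^{-3/2}\,dg\ll\frac1L,
\]
since both factors of the integrand are square integrable.
\end{proof}

\subsection{Applying the Poisson summation formula}

The next lemma is a form of the functional equation of Godement and Jacquet \cite{GJ}.

\begin{lemma}\label{poisson}
Let $\nu\geq3$. Suppose that $F$ is bounded, continuous and spherical at every $r$, and that $e_\nu^*F=F$. If $LL'=q$, then
\[
L\int gF\,d\mu_L(g)=L'\int gw_\nu F\,d\mu_{L'}(g).
\]
\end{lemma}

\begin{proof}
Let $\xi$ be the indicator function of $\Z_p^\times$. Its Fourier transform is $\hat\xi=1_{\Z_p}-p^{-1}1_{p^{-1}\Z_p}$. Define a Schwartz function $\Theta=\prod_v\Theta_v$ on $M_2(\A)$ as follows. At $r$ we take the indicator function of $M_2(\Z_r)$, and
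\[
\Theta_\infty\mat abcd=e^{-\pi(a^2+b^2+c^2+d^2)/L},\qquad\Theta_p\mat abcd=\xi(a)\xi(d)\hat\xi(b)\hat\xi(c/q).
\]
Integration against $\Theta_p$ is the operator $\mathrm{vol}(K_{[0,\nu]})\,e_\nu^*$.

Take Fourier transforms with respect to the pairing $ad'+da'-bc'-cb'$. Then $\widehat\Theta_r=\Theta_r$, and
\begin{gather*}
\widehat\Theta_\infty\mat abcd=L^2e^{-\pi L(a^2+b^2+c^2+d^2)},\\
\widehat\Theta_p\mat abcd=q^{-1}\hat\xi(a)\hat\xi(d)\xi(qb)\xi(c)=q^{-1}\Theta_p\bigl(\mat abcd w_\nu\bigr).
\end{gather*}
Since $\nu\geq3$, both $\Theta_p$ and $\widehat\Theta_p$ vanish on singular matrices.

Let $\mathrm{GL}_2(\A)^1$ be the kernel of $|\det|$, and write $x_*=x/\det x$. For $x,y\in\mathrm{GL}_2(\A)^1$, Poisson summation over $M_2(\Q)$ gives
\[
\sum_{\gamma\in\mathrm{GL}_2(\Q)}\Theta(x^{-1}\gamma y)=\sum_{\gamma\in\mathrm{GL}_2(\Q)}\widehat\Theta(x_*^{-1}\gamma y_*).
\]
The automorphism $y\mapsto y_*$ preserves the measure and $F$. We integrate against $F(y)$ and unfold:
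\[
\int_{\mathrm{GL}_2(\A)^1}\Theta(g)\,gF\,dg=\int_{\mathrm{GL}_2(\A)^1}\widehat\Theta(g)\,gF\,dg .
\]
If the components of $g$ at the primes $r$ have determinant $\ell$ up to units, then $|\det g_\infty|=\ell$ on the left and $|\det g_\infty|=\ell/q$ on the right. Up to a common constant, the two sides are therefore $L^2\int gF\,d\mu_L$ and $L^2q^{-1}L'^2\int gw_\nu F\,d\mu_{L'}$.
\end{proof}

\subsection{Proof of theorem \ref{key}}

Write $Y=Y_\Phi$, and put
\[
S(L,j)=\int B_j(\Phi_{gh},\Phi_{gh})\,d\mu_L(g),\qquad\sigma_L=\int\sigma_{\Phi_{gh},\Phi_{gh}}\,d\mu_L(g).
\]
Let $S^*$ be defined in the same way, with $\varphi_1$ replaced by $\overline{\varphi_1}$. Everything said below about $S$ also applies to $S^*$.

By lemmas \ref{local} and \ref{means}, the measure $\sigma_L$ is nonnegative and has mass $O(Y(L))$. Moreover,
\begin{equation}\label{step}
S(L,j)-S(L,j-2)=\int_{\mathcal A}\alpha^j\,d\sigma_L+O(Y(L))\qquad(j\geq6).
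\end{equation}
Since $S(L,j)\ll Y(L)$ for $j=4,5$, it follows that
\begin{equation}\label{trivial}
S(L,j)\ll p^{j\theta}Y(L)\qquad(j\geq4).
\end{equation}

We apply lemma \ref{poisson} at level $p^j$ to $F=h\varphi_1^\flat\cdot\overline{w_jh\varphi_1^\flat}$, for which $w_jF=\overline F$. Take the inner product with $\varphi_2^\flat\cdot\overline{w_j\varphi_2^\flat}$ and regroup as in \eqref{regroup}. The constant components are bounded by lemma \ref{means}, and we obtain
\begin{equation}\label{fe}
S(L,j)=\frac{L'}LS^*(L',j)+O\Bigl(\frac{p^{j/2}}L\Bigr),\qquad L'=\frac{p^j}L .
\end{equation}

Fix $J$, and let $K$ be the least constant such that
\[
\max(|S(L,j)|,|S^*(L,j)|)\leq K\Bigl(\frac{p^j}{L^2}\Bigr)^\theta Y(L)\qquad(4\leq j\leq J,\ 0<L\leq p^{j/2}).
\]
It is finite by \eqref{trivial}. We claim that for every $N\geq1$
\begin{equation}\label{selfbound}
K\ll N^{1/4}(1+K/N),
\end{equation}
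with a constant independent of $N$ and $J$.

Take $(L,j)$ in the above range. If $L\leq p^4N$, the required bound follows from \eqref{trivial}. Otherwise, choose an even $i$ with
\[
L^2/(pN)^2<p^i\leq L^2/N^2 .
\]
Then $8\leq i\leq j$. For $n\in\{i-2,i-1,i\}$ and $L'=p^n/L$ we have
\[
L'\leq p^{n/2},\qquad L'/L\ll N^{-2},\qquad(p^n/L'^2)^\theta\ll N^{1/4},\qquad Y(L')\ll N^{3/4}Y(L).
\]
Thus \eqref{fe} gives $S(L,n)\ll(1+K/N)Y(L)$. Since $i$ is even and $\sigma_L\geq0$, formula \eqref{step} implies
\begin{equation}\label{positive}
\int_{\mathcal A}|\alpha|^i\,d\sigma_L\ll(1+K/N)Y(L).
\end{equation}
Now use $|\alpha|\leq p^\theta$, and sum \eqref{step} from $i-1$ or $i$ up to $j$. This gives
\[
S(L,j)\ll p^{(j-i)\theta}(1+K/N)Y(L)\ll N^{1/4}(1+K/N)\Bigl(\frac{p^j}{L^2}\Bigr)^\theta Y(L),
\]
which proves \eqref{selfbound}.

Taking for $N$ a sufficiently large constant, we get $K\ll1$ uniformly in $J$. If $L>p^4N$, the theorem now follows from \eqref{positive}, since $p^i\asymp L^2$. If $L\leq p^4N$, it follows from the bound for the mass of $\sigma_L$. \qed

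\subsection{Returning to the fifth moment}

Given $y_2,\dots,y_5$, put
\[
\mathcal B(L,j)=\frac{p^{j/2}}L\,\widehat M_j\Bigl(\log\frac{p^{j/2}}{2\pi L},y_2,\dots,y_5\Bigr).
\]
This is the sum over triples in proposition \ref{rep}, taken at level $p^j$. Let $\mathcal C(L,j)$ and $\varsigma_L$ be the same sum with $B_j$ replaced by $C_j$ and by $\sigma$ respectively. By lemma \ref{local},
\begin{equation}\label{split}
\mathcal B(L,j)-\mathcal B(L,j-2)=\mathcal C(L,j)+\int_{\mathcal A}\alpha^j\,d\varsigma_L\qquad(j\geq6).
\end{equation}

\begin{cor}\label{mixed}
Let $s=|y_2+y_3|+|y_4+y_5|$ and $s'=|y_2-y_3|+|y_4-y_5|$. Then
\[
|\mathcal C(L,j)|+\int_{\mathcal A}|\alpha|^j\,d|\varsigma_L|\ll\Bigl(1+\frac{p^j}{L^2}\Bigr)^\theta\Bigl(1+\frac{e^{s/4}}{L^{3/16}}\Bigr)\Bigl(1+\frac{e^{s'/4}}{L^{3/16}}\Bigr).
\]
\end{cor}

\begin{proof}
By \eqref{bergman}, we have $\beta(g)\ll\int e^{-\pi\|gh^{-1}\|^2}\|h\|^{-4}\,dh$. Split the sum over $\ell$ into the ranges $\ell\leq L$ and $2^{n-1}L<\ell\leq2^nL$. For every $H\geq0$ we get
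\[
\int H\,d|\rho_L|\ll\sum_{n\geq0}2^{-8n}\int_{G(\R)}\|h\|^{-4}\int H(gh)\,d\mu_{2^nL}(g)\,dh .
\]
The function $\|h\|^{-4}$ is integrable. Hence theorem \ref{key} and the first bound of lemma \ref{means} remain true with $|\rho_L|$ in place of $\mu_L$. The corollary follows by Cauchy's inequality, which applies to the measures $\sigma_{F,F'}$ because they are sesquilinear and $\sigma_{F,F}\geq0$.
\end{proof}

\section{Tempered part: asymptotic vanishing}\label{tempered}

In this section $y_2,\dots,y_5$ are fixed, and implied constants may depend on them.

\begin{theorem}\label{vanish}
As $L\to\infty$, one has $\sup_{j\geq6}|\mathcal C(L,j)|\to0$.
\end{theorem}

\subsection{Approximation by Hecke operators}

The Hecke operators act diagonally on $L^2(X\times X)$ by
\[
T_r\Phi(x,x')=r^{-1/2}\int_{\Hk_r}\Phi(x\gamma,x'\gamma)\,d\gamma .
\]

\begin{prop}\label{approx}
Let $\mathcal S$ be a set of primes with $p\notin\mathcal S$ and $\sum_{r\notin\mathcal S}1/r<\infty$. Let $\Phi,\Psi$ be pairs, and let $\varepsilon>0$. There is a real polynomial $Q$ in finitely many $T_r$, $r\in\mathcal S$, such that
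\[
\|Q\Phi-\Omega\Phi\|\leq\varepsilon,\qquad\|Q\Psi-\Omega\Psi\|\leq\varepsilon .
\]
\end{prop}

\begin{proof}
Let $t=(t_1,t_2)$ with $t_1,t_2>0$. Put $s_1=|t_1-t_2|$, $s_2=t_1+t_2$ and $c_r(s)=2\cos(s\log r)$.

Let $m_{t,r}$ be the spectral measure of $T_r$ at the product of the spherical unit vectors of $\pi_{t_1,r}$ and $\pi_{t_2,r}$. The tensor product of these representations is tempered, so $m_{t,r}$ is supported in $[-2,2]$. If $\omega_1,\omega_2$ are the two spherical functions, then \eqref{macdonald} gives
\begin{equation}\label{moments}
\begin{split}
\int x\,dm_{t,r}&=\frac{r+1}{\sqrt r}\,\omega_1(1)\omega_2(1)=\frac{c_r(s_1)+c_r(s_2)}{\sqrt r}+O(r^{-3/2}),\\
\int x^2\,dm_{t,r}&=\frac{r+1}r+(r+1)\,\omega_1(2)\omega_2(2)=1+O(1/r).
\end{split}
\end{equation}
Let $m_t=\prod_{r\in\mathcal S}m_{t,r}$, a probability measure on $[-2,2]^{\mathcal S}$. The component $\Phi^t$ of $\Phi$ in $\pi_{t_1}\otimes\pi_{t_2}$ is a pure tensor. Therefore
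\begin{equation}\label{distance}
\|Q\Phi-\Omega\Phi\|^2=\int\|\Phi^t\|^2\int|Q(x)-t_1^2-t_2^2|^2\,dm_t(x)\,dt ,
\end{equation}
and similarly for $\Psi$. We shall show that $s_1$ and $s_2$ can be recovered from an $m_t$-typical point $x=(x_r)$.

For $P\geq3$ put
\[
W_P(s)=\sum_{r\in\mathcal S,\ r\leq P}\frac{x_rc_r(s)}{\sqrt r}.
\]
Let $I\subset(0,\infty)$ be a closed interval with rational endpoints. We call $I$ \emph{charged} at $x$ if
\[
\sup_P\frac1{\log P}\int_Ie^{W_P(s)}\,ds=\infty .
\]
For almost every $t$, the numbers $s_1,s_2$ are distinct and irrational. Fix such a $t$. We claim that, $m_t$-almost surely, $I$ is charged if and only if it contains $s_1$ or $s_2$.

The prime number theorem gives
\begin{equation}\label{mertens}
\sum_{r\in\mathcal S,\ r\leq P}\frac{c_r(s)^2}r=2\log\log P+O(1),\qquad\sum_{r\in\mathcal S,\ r\leq P}\frac{c_r(s)c_r(s')}r=O(1),
\end{equation}
locally uniformly for distinct positive $s,s'$.

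Suppose first that $s_1,s_2\notin I$. By \eqref{moments} and \eqref{mertens}, the expectation with respect to $m_t$ satisfies $\mathbb Ee^{W_P(s)}\asymp\log P$, uniformly for $s\in I$. The integrals $\int_Ie^{W_P(s)}/\mathbb Ee^{W_P(s)}\,ds$ form a nonnegative martingale, so they are almost surely bounded. Thus $I$ is not charged.

Suppose next that $I$ contains $s_i$, which is then an interior point. Let $\overline W_P$ be the mean of $W_P$ over $[s_i,s_i+1/\log P]$. For large $P$, Jensen's inequality gives
\[
\frac1{\log P}\int_Ie^{W_P(s)}\,ds\geq\exp\bigl(\overline W_P-2\log\log P\bigr).
\]
The coefficient of $x_r$ in $\overline W_P$ is $r^{-1/2}(c_r(s_i)+O(\log r/\log P))$. By \eqref{moments} and \eqref{mertens}, the mean and the variance of $\overline W_P$ are both $2\log\log P+O(1)$. The summands are independent and bounded, so the central limit theorem applies. For every fixed $K$, the probability that $\overline W_P-2\log\log P>K$ tends to $1/2$. Hence $I$ is charged with probability at least $1/2$. Changing finitely many $x_r$ does not affect this event, so by Kolmogorov's zero-one law its probability is $1$. The claim is proved.

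Thus, almost surely, $s_1$ is the infimum of the right endpoints of the charged intervals, and $s_2$ is the supremum of their left endpoints. Since $t_1^2+t_2^2=(s_1^2+s_2^2)/2$, there is a real Borel function $\varkappa$ on $[-2,2]^{\mathcal S}$, independent of $t$, such that
\[
\varkappa(x)=t_1^2+t_2^2\quad\text{for $m_t$-almost all $x$ and almost all $t$.}
\]
This function is square integrable for the finite measure $\int(\|\Phi^t\|^2+\|\Psi^t\|^2)\,m_t\,dt$. By the Stone--Weierstrass theorem, polynomials are dense in the corresponding $L^2$-space. Choosing $Q$ close to $\varkappa$ and applying \eqref{distance} completes the proof.
\end{proof}

\subsection{Proof of theorem \ref{vanish}}

We treat one triple $(\Phi,\Psi,V)$, and let $0<\varepsilon<1$. In this proof the implied constants do not depend on $\varepsilon$.

We need polynomials $Q$ that avoid the prime factors of $\ell$. For $a\in\widehat\Z$, let $\mathcal S(a)=\{r\neq p:r\nmid a\}$. The mean value of $\sum_{r\mid a}1/r$ over $\widehat\Z$ is finite. So, for almost every $a$, proposition \ref{approx} provides a polynomial $Q_a$ in the $T_r$ with $r\in\mathcal S(a)$. The elements of $\widehat\Z$ coprime to the primes occurring in $Q_a$ form an open and closed neighbourhood of $a$. Finitely many of these neighbourhoods cover a set of measure at least $1-\varepsilon^2$.

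We obtain a finite list of polynomials and a periodic set $\mathcal X$ of integers of density at most $\varepsilon^2$. Every $\ell\notin\mathcal X$ is coprime to the primes occurring in some $Q$ of the list.

Take such $\ell$ and $Q$, and let $g\in G(\R)\times\Hk_\ell$. Then $(Q\Phi)_g=Q(\Phi_g)$ and $(Q\Psi)_g=Q(\Psi_g)$. Put $\Xi=\Omega\Phi-Q\Phi$ and $\Xi'=\Omega\Psi-Q\Psi$. By lemma \ref{local} and the boundedness of $\Phi$ and $\Psi$,
\begin{equation}\label{commutator}
\begin{split}
C_j((\Omega\Phi)_g,\Psi_g)-C_j(\Phi_g,(\Omega\Psi)_g)&=C_j(\Xi_g,\Psi_g)-C_j(\Phi_g,\Xi'_g)\\
&\ll\|\Xi_g\|+\|\Xi_g'\| .
\end{split}
\end{equation}
The function $|\Xi|^2$ is a finite sum of tensor products of functions to which \eqref{mixing} applies. Hence, uniformly for $g\in G(\R)$,
\[
\int_{\Hk_\ell}\|\Xi_{g\gamma}\|^2\,d\gamma=\sigma_1(\ell)\|\Xi\|^2+O_Q(\ell^{5/8})\leq2\varepsilon^2\sigma_1(\ell)
\]
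once $\ell$ is large. The same holds for $\Xi'$. By Cauchy's inequality, the integers $\ell\notin\mathcal X$ contribute $O(\varepsilon)+o(1)$ to $\mathcal C(L,j)$.

For $\ell\in\mathcal X$, the left side of \eqref{commutator} is $O(1)$. Since $\sigma_1(\ell)/\ell$ is bounded in mean square, these integers contribute
\[
\ll L^{-2}\sum_{\ell\in\mathcal X}\sigma_1(\ell)(1+\ell/L)^{-10}\ll\varepsilon+o(1).
\]
All bounds are uniform in $j$, and $\varepsilon$ is arbitrary. \qed

\section{Non-diagonal term: asymptotic evaluation}\label{conclusion}

\subsection{Proof of theorem \ref{fouriermain}(i)}

Let $\mathcal E_\nu=\sup_{\by}|\widehat E_\nu(\by)|e^{|\by|/13}$. This is finite by proposition \ref{short}.

Let $\nu\geq6$, and let $\by$ be dominant with $\Sigma\by<\frac45\log q$. Put $\by^-=(y_1-\log p,y_2,\dots,y_5)$ and $L=\hat qe^{-y_1}$. By \eqref{split} and corollary \ref{mixed},
\begin{equation}\label{difference}
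\widehat M_\nu(\by)-\frac1p\widehat M_{\nu-2}(\by^-)\ll e^{-3y_1/4}\Bigl(1+\frac{e^{s/4}}{L^{3/16}}\Bigr)\Bigl(1+\frac{e^{s'/4}}{L^{3/16}}\Bigr).
\end{equation}
Dominance gives $0\leq s'\leq s$, $s+s'\leq4y_1$ and $\Sigma\by=y_1+s$. In particular $q\geq e^{5(y_1+s)/4}$, so that $L^{-3/16}\ll e^{(9y_1-15s)/128}$. Consequently
\[
\frac{e^{s'/4}}{L^{3/16}}\leq\frac{e^{s/4}}{L^{3/16}}\ll e^{(17s+9y_1)/128}\leq e^{77y_1/128}
\]
and
\[
\frac{e^{(s+s')/4}}{L^{3/8}}\ll e^{(17(s+s')+18y_1)/128}\leq e^{86y_1/128}.
\]
Thus \eqref{difference} is $O(e^{-5y_1/64})$, and $5/64>1/13$.

By \eqref{dbound} and $\Sigma(\epsilon\by)\leq\Sigma\by$, all the terms $\widehat D_\nu(\epsilon\by)$ and $\widehat D_{\nu-2}(\epsilon\by^-)$ are $O(q^{-1/3})=O(e^{-y_1/3})$. Hence
\[
|\widehat E_\nu(\by)|\leq p^{-1}|\widehat E_{\nu-2}(\by^-)|+O(e^{-y_1/13}).
\]
We have $|\by^-|\geq|\by|-\log p$, and proposition \ref{short} covers the remaining dominant $\by$. Therefore
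\[
\mathcal E_\nu\leq p^{-12/13}\mathcal E_{\nu-2}+O(1),
\]
and $\mathcal E_\nu$ is bounded. \qed

\subsection{Proof of theorem \ref{fouriermain}(ii)}

Fix $\by$ and put $L_\nu=\hat qe^{-y_1}$. By \eqref{dbound}, it is enough to show that $\widehat M_\nu(\by)\to0$. Equivalently, we need $\mathcal B(L_\nu,\nu)\to0$.

By part (i) and \eqref{dbound}, the functions $\widehat M_j$ are uniformly bounded. Hence
\[
\mathcal B(L_\nu,\nu-n)\ll_{\by}p^{-n/2}\qquad(0\leq n\leq\nu-4).
\]
By corollary \ref{mixed}, the measures $\alpha^\nu\,d\varsigma_{L_\nu}(\alpha)$ on the compact set $\mathcal A$ have bounded total variation. Every sequence of $\nu$ tending to infinity therefore has a subsequence along which these measures converge weakly to a measure $\varsigma$, and $\mathcal B(L_\nu,\nu-n)$ converges to a number $b_n$ for each $n\geq0$. Formula \eqref{split} and theorem \ref{vanish} give
\[
b_n-b_{n+2}=\int_{\mathcal A}\alpha^{-n}\,d\varsigma(\alpha),\qquad b_n\ll_{\by} p^{-n/2}.
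\]

Consider the function
\[
x\mapsto\int_{\mathcal A}\frac{d\varsigma(\alpha)}{1-x/\alpha}.
\]
It is holomorphic outside $\mathcal A$ and tends to zero at infinity. Its Taylor series at the origin is $\sum(b_n-b_{n+2})x^n$, which converges in the disc $|x|<\sqrt p$. This disc contains $\mathcal A$, and it stays connected when $\mathcal A$ is removed. The function therefore extends to an entire function, and by Liouville's theorem it is zero.

Thus $b_n=b_{n+2}$ for all $n$. Since $b_n\to0$, we get $b_0=0$. This proves theorem \ref{fouriermain}, and with it theorem \ref{main}. \qed

\subsection{Letting the shifts tend to zero}

\begin{proof}[Proof of corollary \ref{central}]
Take $\bz=0$ in theorem \ref{main}, and put $N=\log\hat q$. The main term is a polynomial in $N$ of degree at most $10$. Its part of degree $10$ is
\[
(1-1/p)^{11}A(0)\lim_{\bz\to0}\sum_\epsilon e^{N\Sigma(\epsilon\bz)}\prod_{i<j}(\epsilon_iz_i+\epsilon_jz_j)^{-1}.
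\]
Summing over all $32$ choices of signs doubles the limit. The product $\prod_{i<j}(z_i+z_j)^{-1}$ is the quotient of the Vandermonde determinants in the $z_i$ and in the $z_i^2$. The limit is therefore
\[
\frac12\det\Bigl(\frac{2N^{2n-m}}{(2n-m)!}\Bigr)_{0\leq m,n\leq4}=2^{14}N^{10}\prod_{n=1}^4\frac{n!}{(2n)!}=\frac{(2N)^{10}}{302400},
\]
where the entries with $2n<m$ are zero. Finally, $A(0)$ is found from
\[
\frac2\pi\int_0^\pi\frac{\sin^2\vartheta\,d\vartheta}{(1-2\sqrt x\cos\vartheta+x)^5}=\frac{1+3x+x^2}{(1-x)^7}
\]
with $x=1/r$.
\end{proof}

\appendix
\section{A mean value estimate for divisor functions}

\begin{lemma}\label{sieve}
Let $a$ be a measurable function with $|a(t)|\leq te^{-t^2}$ for $t>0$. For all $N>0$,
\[
\sum_{n\geq1}e^{-n/N}\Bigl|\int_0^\infty a(t)\tau_t(n)\,dt\Bigr|^2\ll N .
\]
\end{lemma}

\begin{proof}
The bound is trivial for $N\leq1$, so let $N>1$. By Ramanujan's identity,
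\[
\sum_ne^{-n/N}\tau_t(n)\tau_{t'}(n)=\frac1{2\pi i}\int_{(2)}\frac{\prod_{\pm,\pm}\zeta(s\pm it\pm it')}{\zeta(2s)}\,\Gamma(s)N^s\,ds .
\]
For $t\neq t'$ we move the contour to $\Re s=3/4$. After integration against $a(t)\overline{a(t')}$, the new line contributes $O(N^{3/4})$. The residue at $s=1+it+it'$ is
\[
N^{1+it+it'}\zeta(1+2it)\zeta(1+2it')K(t+t'),\qquad K(x)=\frac{\Gamma(1+ix)\zeta(1+2ix)}{\zeta(2+2ix)}.
\]
The other three residues are obtained by changing the signs of $t$ and $t'$. We integrate each residue separately, taking the principal value at $t=t'$.

We have $K(x)=c/x+O(1)$ on $\R$, for some constant $c$. The functions $a(t)\zeta(1\pm2it)N^{\pm it}$ are bounded in both $L^1$ and $L^2$. Since the Hilbert transform is bounded on $L^2$, each residue contributes $O(N)$.
\end{proof}

\end{document}
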